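\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,lmodern,mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\bic}{\mathrm{BIC}}
\newcommand{\dsic}{\mathrm{DSIC}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\val}{\mathrm{Val}}
\newcommand{\LL}{\mathcal L}

\title{Duality and the Revenue Cost of Dominant Strategies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much revenue a seller of many items can lose by requiring
dominant-strategy rather than Bayesian truthfulness from $n$ independent
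bidders. The worst-case ratio between the two optimal revenues is
$(1+o(1))\ln n$ for general valuations and $(\frac12+o(1))\ln n$ for subadditive
ones. It is $\Theta(\sqrt{\log n})$ for gross-substitutes, submodular and XOS
valuations. The lower bounds come from an explicit solution of the dual of the
dominant-strategy program, made of perfect matchings that change with the bids
of the other bidders. We also show that the ratio is bounded by a constant for
additive and for unit-demand bidders, however their item values are correlated.
Finally, for subadditive bidders with independent items, a deterministic
dominant-strategy auction earns a constant fraction of the optimal Bayesian
revenue.
\end{abstract}

\section{Introduction}

A seller offers $m$ items to $n$ bidders, whose valuations are private and are
drawn independently from known distributions. She wants to maximize her expected
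revenue, and she must choose between two standards of truthfulness. In a
\emph{Bayesian incentive compatible} (BIC) auction, honest bidding is best on
average over the honest bids of the others. In a \emph{dominant-strategy
incentive compatible} (DSIC) auction it is best whatever the others bid. The
second guarantee is much more robust, since it does not rest on the bidders'
beliefs. This paper is about its price.

With one item the price is zero: Myerson's optimal BIC auction is
DSIC~\cite{Mye}. More generally, the two notions are equivalent for independent
one-dimensional types with linear utilities~\cite{MV,GGKMS}.

With several items the equivalence fails. Tang and Wang~\cite{TW} and
Yao~\cite{Yao17} found two-item instances in which BIC auctions earn strictly
more, but by small constant factors. \emph{Do dominant strategies always secure
a constant fraction of the optimal revenue from independent bidders?} To our
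knowledge, no instance with a large ratio was known, and constant upper bounds
were known only when each bidder's values are also independent across items. We
show that the answer is no, already for identically distributed
gross-substitutes bidders, and we find the order of the worst ratio for each of
the standard valuation classes:
\begin{center}
\begin{tabular}{lll}
\hline
Valuations & Across items & Worst ratio\\
\hline
general & any correlation & $\ln n\pm O(\log\log n)$\\
subadditive & any correlation & $(\frac12+o(1))\ln n$\\
gross substitutes, submodular, XOS & any correlation & $\Theta(\sqrt{\log n})$\\
additive & any correlation & at most $4$\\
unit-demand & any correlation & at most $80$\\
subadditive & independent & at most $4800$\\
\hline
\end{tabular}
\end{center}

Earlier upper bounds come from the study of simple auctions with independent
items. There the ratio is constant for unit-demand bidders~\cite{CMS}, for
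additive bidders (Yao~\cite{Yao15}, and Cai, Devanur and Weinberg~\cite{CDW}
with the factor $8$), and for XOS bidders (Cai and Zhao~\cite{CZ}). For
subadditive bidders, Cai and Zhao obtained $O(\log m)$, and D\"utting,
Kesselheim and Lucier~\cite{DKL} improved this to $O(\log\log m)$. Cai, Chen and
Wu~\cite{CCW} reached a constant with auctions analyzed at Bayes--Nash
equilibrium. The last row of the table obtains a constant in dominant
strategies. When items are correlated, simple auctions give no approximation
even for one bidder~\cite{BCKW,HN}, and positive results have been proved
against weaker benchmarks such as buy-many revenue~\cite{CCDHKR}. Our benchmark
is always the unrestricted BIC optimum.

To separate the two notions one must bound the revenue of \emph{every}
randomized DSIC auction. For this we use the method of Giannakopoulos and
Koutsoupias~\cite{GK}. They treat the utilities as the variables of a linear
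program, keep only the local incentive constraints, and integrate by parts. The
resulting dual asks for a field of bounded divergence, which they construct from
a bipartite matching. They apply this to one bidder with uniform values. Their
program, however, is written for many bidders and dominant strategies, so its
dual variables may depend on the \emph{whole} bid profile. That dependence is
what we exploit. Since our type spaces are finite, we express the field in the
language of flows and virtual values that~\cite{CDW} developed for BIC auctions.

Among recent developments, Okada and Mikami~\cite{OM} found optimal DSIC auctions
for two bidders and two items uniform on $[c,c+1]$ with $c$ large, and Jiang,
Parkes and Wang~\cite{JPW} computed dual certificates numerically. For a single
additive bidder, Giannakopoulos and Hahn~\cite{GH} and Huang~\cite{Hua}
sharpened the guarantees of simple auctions.

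\subsection{Model and Notation}

Write $[n]=\{1,\dots,n\}$ and let $M$ be the set of items. A \emph{valuation} is
a monotone function $v:2^M\to[0,\infty)$ with $v(\emptyset)=0$. For a lottery
$x$ over bundles, $v(x)$ is its expected value. Bidder $i$ has a finite set
$T_i$ of types. Type $t_i$ has probability $f_i(t_i)>0$ and valuation
$v_i^{t_i}$, which we shorten to $v_i$ when the type is clear. The types of
different bidders are independent.

\subsubsection{Valuation Classes}

A valuation is \emph{additive} if $v(S)=\sum_{j\in S}v(\{j\})$, and
\emph{unit-demand} if $v(S)=\max_{j\in S}v(\{j\})$. It is \emph{XOS} if it is a
maximum of additive valuations, and \emph{subadditive} if
$v(S\cup S')\le v(S)+v(S')$. A \emph{matroid valuation} is a positive multiple
of a matroid rank function. We use the standard inclusions (see~\cite{LLN,PL})
\[
\text{matroid}\subseteq\text{gross substitutes}\subseteq\text{submodular}
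\subseteq\text{XOS}\subseteq\text{subadditive}.
\]
Following~\cite{RW}, we say that the \emph{items are independent} if each type
is a tuple $(t_{ij})_{j\in M}$ of independent coordinates and $v_i^{t_i}(S)$
depends only on $(t_{ij})_{j\in S}$. We assume this only in
Theorem~\ref{thm:indep}.

\subsubsection{Mechanisms and the Two Optimal Revenues}

An \emph{allocation} is a tuple $(S_1,\dots,S_n)$ of disjoint bundles. A
mechanism maps each profile $t$ of reports to a lottery over allocations and to
payments $P_i(t)$. Let $x_i(t)$ be bidder $i$'s lottery and
$u_i(t)=v_i^{t_i}(x_i(t))-P_i(t)$ her utility. The mechanism is DSIC if
\begin{equation}\label{eq:ic}
u_i(s,t_{-i})-u_i(t)\ge (v_i^s-v_i^{t_i})(x_i(t))
\qquad\text{and}\qquad u_i(t)\ge0
\end{equation}
for all $i$, $t$ and $s\in T_i$. The first inequality says that type $s$ does
not gain by reporting $t_i$. The second is individual rationality, which we
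include in both notions. The mechanism is BIC if both inequalities hold in
expectation over $t_{-i}$. We denote the two optimal expected revenues by
$\dsic$ and $\bic$. Clearly $\dsic\le\bic$. We ignore the trivial case in which
all valuations are zero, so $\dsic>0$.

\subsubsection{VCG with Fees}\label{sec:vcg}

We will use the following classical family of auctions. Fix a compact range of
outcomes $\omega$, each consisting of a lottery over allocations and fees
$c_i(\omega)\ge0$. Assume that the range is closed under replacing one bidder's
bundle by $\emptyset$ and her fee by $0$. \emph{VCG with fees} selects an
outcome $\omega^*$ that maximizes $\sum_k(v_k-c_k)(\omega)$, and charges bidder
$i$
\[
c_i(\omega^*)+\max_\omega\sum_{k\ne i}(v_k-c_k)(\omega)
-\sum_{k\ne i}(v_k-c_k)(\omega^*)\ \ge\ c_i(\omega^*).
\]
Her utility equals the objective minus a term that she cannot influence, and the
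closure property makes it nonnegative. So the auction is DSIC and collects at
least the fees.

\section{Outline of Our Work}

We first describe the main ideas informally.

\subsection{Duality with and without the Other Bids}

A dual solution sends flow from each type to the types it might imitate. It
certifies low revenue when every type is imitated by a richer one that has the
same taste for her bundle. To bound BIC revenue, the imitators must be chosen
once and for all. To bound DSIC revenue, they may be chosen afresh for each
profile of the other bidders (Section~\ref{sec:duality}). We therefore look for
an instance in which every type has a good imitator at almost every profile,
but has no good imitator on average.

\subsection{The Lock-and-Key Instance}

In our instance (Section~\ref{sec:instance}) the items are divided into markets.
Each bidder has a private home market, which fixes the scale of her values, and
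a private key. Two bidders can both get what they like in their home market only
if it is partitioned according to a \emph{lock} that lists both of their keys.
Each one's bundle then records the key of the other. A richer type likes such a
bundle when it correctly guesses part of that other key. The guess almost always
fails on average, so a BIC auction can charge a different price in each market.
Once the other bids are fixed, the correct guesses form perfect matchings
between richer and poorer types. These matchings give the dual solution
(Section~\ref{sec:separation}).

\subsection{From Bayesian to Dominant Strategies}

For the upper bounds we take the interim lotteries of an optimal BIC auction,
discount their prices, and sell them through VCG with fees. The additional
revenue lost is controlled by the value lost when independent draws from these
lotteries collide. The valuation class determines the size of this loss, and
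the resulting bounds match the lower bounds (Section~\ref{sec:tight}). For
additive bidders the loss can itself be collected as revenue. Unit-demand
bidders and independent items need different auctions, whose prices are read
off from complementary slackness (Section~\ref{sec:constant}).

\section{Duality}\label{sec:duality}

The primal program maximizes $\E\sum_i[v_i(x_i(t))-u_i(t)]$ subject
to~\eqref{eq:ic}. Its incentive constraints bound differences of the utility,
just as the constraints in~\cite{GK} bound its derivatives. Give the constraint
that $s$ does not imitate $t_i$ a multiplier $z_i(s,t_i;t_{-i})\ge0$, which we
view as a flow from $s$ to $t_i$. Define the \emph{virtual valuation}
\[
\varphi_i(t,S)=v_i^{t_i}(S)-\frac1{f_i(t_i)}\sum_{s\in T_i}
z_i(s,t_i;t_{-i})\,(v_i^s-v_i^{t_i})(S).
\]
The dual program is the following.
\begin{mdframed}
Minimize $\E\,y(t)$ over $y$ and $z\ge0$, subject to
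\begin{align}
\sum_s z_i(t_i,s;t_{-i})-\sum_s z_i(s,t_i;t_{-i})&\le f_i(t_i)
&&\text{for all $i$ and $t$},\label{eq:div}\\
\sum_i\varphi_i(t,S_i)&\le y(t)
&&\text{for all $t$ and allocations $(S_i)$}.\label{eq:supply}
\end{align}
\end{mdframed}

\begin{mdframed}
\begin{lemma}[Weak Duality]\label{lem:weak}
Every feasible dual solution satisfies $\dsic\le\E\,y(t)$.
\end{lemma}
\end{mdframed}

\begin{proof}
Fix a DSIC mechanism, a bidder $i$ and a profile $t_{-i}$, which we omit from
the notation. By~\eqref{eq:div} and $u_i\ge0$, then summation by parts, and then
the incentive constraints,
\begin{align*}
\sum_{t_i}f_i(t_i)u_i(t_i)
&\ge\sum_{t_i}u_i(t_i)\sum_s\big(z_i(t_i,s)-z_i(s,t_i)\big)\\
&=\sum_{s,t_i}z_i(s,t_i)\big(u_i(s)-u_i(t_i)\big)
\ge\sum_{s,t_i}z_i(s,t_i)\,(v_i^s-v_i^{t_i})(x_i(t_i)).
\end{align*}
Hence bidder $i$'s expected payment is at most $\E\,\varphi_i(t,x_i(t))$. Sum
over $i$ and apply~\eqref{eq:supply} to each allocation in the lottery.
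\end{proof}

\begin{remark}\label{rem:ir}
If the slack in~\eqref{eq:div} does not depend on $t_{-i}$, the proof needs
$u_i\ge0$ only in expectation over $t_{-i}$. Our solution has this property. The
separation is thus caused by the incentive constraints, and it persists under
interim individual rationality.
\end{remark}

\section{The Lock-and-Key Instance}\label{sec:instance}

Fix a prime $G$ with $5\le G\le n$ and a number $\eta\in(0,\frac12]$. Set
\[
Q=\lceil 2n/G\rceil,\qquad \lambda=n/Q\in[G/3,\,G/2].
\]

\paragraph{Markets.}
There are $Q$ markets, numbered $1,\dots,Q$. Define
$0=Q_0<Q_1<\dots<Q_L=Q$ by starting at $Q$ and applying
$Q_{k-1}=\lfloor(1-\eta)Q_k\rfloor$ until $0$ is reached. \emph{Level} $k$
consists of the $\Delta_k=Q_k-Q_{k-1}$ markets $\mu\in(Q_{k-1},Q_k]$, and each
of them has \emph{scale} $\theta_\mu=1/Q_k$. Such a market satisfies
$\mu>(1-\eta)Q_k$, and also $1\le Q_1\le(1-\eta)^{L-1}Q$. Therefore
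\begin{equation}\label{eq:levels}
\sum_{\mu}\theta_\mu\ge(1-\eta)\ln Q,\qquad L\le1+\frac{\ln Q}{\eta}.
\end{equation}

\paragraph{Keys, locks and blocks.}
A \emph{letter} is an element of $\F_G^3$. A \emph{key} is a $G$-tuple of
letters, and its first letter is its \emph{head}. Keys are added coordinatewise.
A \emph{lock} $d=(d_a)_{a\in\F_G}$ holds one key in each \emph{slot} $a$, so it
is a vector in $\F_G^{3G^2}$. The items of each market are two copies of the
points $(\xi_0,\xi)\in\F_G\times\F_G^{3G^2}$. The \emph{block} $B(\mu,d,a)$
consists of the items of market $\mu$ with $\xi_0+\langle d,\xi\rangle=a$. Every
block has $r=2G^{3G^2}$ items, and the $G$ blocks of a lock partition the
market. Systems of mutually crossing partitions like this one are familiar from
communication lower bounds~\cite{Nis}. A bundle $S$ \emph{captures} a block $B$
if $|S\cap B|>(1-\frac1{2G})r$.

\paragraph{Shapes.}
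For a family $\LL$ of blocks we define a valuation $g_\LL$ in one of three
\emph{shapes}. Each shape has a \emph{depth} $\gamma$.
\begin{itemize}
\item \emph{General}, $\gamma=1$: $g_\LL(S)$ is $1$ if $S$ captures a block of
$\LL$, and $0$ otherwise.
\item \emph{Subadditive}, $\gamma=\frac12$: $g_\LL(S)$ is $1$ if $S$ captures a
block of $\LL$, and $\frac12$ for every other nonempty $S$.
\item \emph{Matroid}, $\gamma=\frac1{2G}$:
$\displaystyle g_\LL(S)=\frac1r\min\Big\{|S|,\ r,\
\min_{B\notin\LL}\big((1-\gamma)r+|S\setminus B|\big)\Big\}$.
\end{itemize}

\begin{mdframed}
\begin{definition}[Lock-and-Key instance]
Fix a shape. Each bidder independently draws a uniformly random type
$(\mu,\sigma)$, where $\mu\in[Q]$ is her \emph{home} and
$\sigma=(\sigma_1,\dots,\sigma_Q)$ is a tuple of keys. We call $\sigma_\mu$ her
\emph{home key}. She \emph{likes} the block $B(\nu,d,a)$ in exactly two cases:
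\begin{enumerate}
\item $\nu=\mu$ and $d_a=\sigma_\mu$;
\item $\nu>\mu$ and, for some slot $b\ne a$, the head of $d_b$ is one of the
letters of $d_a+\sigma_\nu$.
\end{enumerate}
Her valuation is $\theta_\mu\,g_{\LL(\mu,\sigma)}$, where $\LL(\mu,\sigma)$ is
the family of blocks she likes.
\end{definition}
\end{mdframed}

Our main result is that this instance separates the two revenues, and that no
instance does substantially better.

\begin{mdframed}
\begin{theorem}[Separation]\label{thm:lower}
For all large $n$ there are instances with $n$ i.i.d.\ bidders and
quasi-polynomially many items in which $\bic/\dsic$ is at least
\begin{enumerate}
\item $\ln n-O(\log\log n)$, with general valuations;
\item $\frac12\ln n-O(\log\log n)$, with subadditive valuations;
\item $\Omega(\sqrt{\log n})$, with matroid valuations.
\end{enumerate}
\end{theorem}

\begin{theorem}[Tightness]\label{thm:upper}
For $n\ge2$ independent bidders and any number of items, $\bic/\dsic$ is at most
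\begin{enumerate}
\item $\ln n+\ln\ln n+O(1)$, for general valuations;
\item $\frac12\ln n+O(\sqrt{\log n})$, for subadditive valuations;
\item $(4+o(1))\sqrt{\ln n}$, for XOS valuations.
\end{enumerate}
\end{theorem}
\end{mdframed}

The next two theorems give the settings in which the ratio stays bounded.

\begin{theorem}\label{thm:simple}
Under arbitrary correlation across items, $\bic\le4\,\dsic$ for additive bidders
and $\bic\le80\,\dsic$ for unit-demand bidders.
\end{theorem}

\begin{theorem}\label{thm:indep}
For subadditive bidders with independent items, a deterministic DSIC auction of
one of the following two forms earns at least $\bic/4800$:
\begin{enumerate}
\item sequential personalized item prices, with at most one item per bidder;
\item VCG with fees, where the fee for a nonempty bundle is a personal entry fee
plus a sum of anonymous item prices.
\end{enumerate}
\end{theorem}

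\subsection{The Two Revenues of the Instance}

Theorem~\ref{thm:lower} rests on two estimates, which hold for all three shapes.
We prove them in Section~\ref{sec:separation}.

\begin{lemma}\label{lem:bic}
In the Lock-and-Key instance,
$\bic\ge(1-\frac3G)(1-\eta)\,\gamma\lambda\ln Q$.
\end{lemma}

\begin{lemma}\label{lem:dsic}
In the Lock-and-Key instance, $\dsic\le\lambda+3\gamma L$.
\end{lemma}

\section{Blocks and Valuations}

This section collects the facts about the instance that the two estimates use.

\begin{lemma}\label{lem:blocks}
Distinct blocks share at most $r/G$ items. If two disjoint bundles capture
blocks of the same market, then these blocks have the same lock and different
slots.
\end{lemma}

\begin{proof}
Distinct blocks are disjoint unless they lie in one market and have different
locks. In that case their two equations are linearly independent, so they share
exactly $r/G$ items.

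Now let $S$ capture $B$ and let $S'$ capture $B'$. Each bundle misses fewer than
$r/(2G)$ items of $B\cap B'$. If $S$ and $S'$ are disjoint, every item of
$B\cap B'$ is missed by one of them, so $|B\cap B'|<r/G$. Within one market this
leaves only the same lock with different slots.
\end{proof}

\begin{lemma}\label{lem:shapes}
The second shape is subadditive and the third is a matroid valuation. All three
take values in $[0,1]$ and have the following properties.
\begin{enumerate}
\item For a block $B$, $g_\LL(B)=1$ if $B\in\LL$, and $g_\LL(B)=1-\gamma$
otherwise.
\item $g_\LL(S)-g_{\LL'}(S)\le\gamma$ always, and the difference is positive
only if $S$ captures a block of $\LL\setminus\LL'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first two shapes the properties are immediate, because a block captures
only itself. The second shape is subadditive since its values on nonempty
bundles lie in $[\frac12,1]$.

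Consider the third shape. We check the matroid axioms in
Appendix~\ref{app:matroid}. Property~1 holds because distinct blocks satisfy
$|B\setminus B'|\ge r-r/G\ge\gamma r$. For Property~2, suppose that
$g_{\LL'}(S)<g_\LL(S)$. The minimum defining $g_{\LL'}(S)$ is then attained at
some $B\in\LL\setminus\LL'$. So $g_{\LL'}(S)\ge1-\gamma$. Moreover
$(1-\gamma)r+|S\setminus B|<|S|$, which says that $S$ captures $B$.
\end{proof}

Finally, let $N_\mu$ be the number of bidders whose home is $\mu$. It has mean
$\lambda\le G/2$ and variance at most $\lambda$, so Chebyshev's inequality gives
\begin{equation}\label{eq:crowd}
\Pr[N_\mu\ge G]\le 2/G.
\end{equation}

\section{Proof of the Separation}\label{sec:separation}

\subsection{A Bayesian Auction}

\begin{proof}[Proof of Lemma~\ref{lem:bic}]
Each bidder reports a home and a home key.\footnote{Several types share one
valuation, but the home and the home key can be recovered from the valuation.
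Also, any DSIC auction on valuations induces one on types. Both lemmas therefore
remain valid if equal valuations are merged.} If more than $G$ bidders report
market $\nu$, nothing is sold there. Otherwise these bidders are given distinct
slots in the order of their indices. We form a lock $d$ by putting their
reported keys in their slots and independent uniform keys in the remaining
slots. The bidder in slot $a$ receives $B(\nu,d,a)$ and pays
\[
p_\nu=\gamma(1-1/G)\,\theta_\nu .
\]

Fix a bidder of type $(\mu,\sigma)$ and let the others be truthful. Her
probability of being served is the same for every report, and it is at least
$1-2/G$ by~\eqref{eq:crowd}. Condition on her being served, in slot $a$. The
keys $d_b$ with $b\ne a$ are then independent and uniform.

If she is truthful she likes her block, and her utility is
$\theta_\mu-p_\mu\ge0$. Reporting $\mu$ with another key leaves the price
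unchanged and cannot raise her value. If she reports $\nu<\mu$, she does not
like her block. If she reports $\nu>\mu$, she likes it only when one of $G-1$
uniform heads falls among $G$ fixed letters. There are $G^3$ letters, so this
has probability at most $1/G$. By Lemma~\ref{lem:shapes}, in both cases her
expected value is at most $\theta_\mu(1-\gamma+\gamma/G)=\theta_\mu-p_\mu$, even
before she pays.

The auction is therefore BIC. Its revenue is at least
$n(1-\frac2G)\frac1Q\sum_\mu p_\mu$, and~\eqref{eq:levels} gives the claim.
\end{proof}

\subsection{The Dual Solution}

\begin{proof}[Proof of Lemma~\ref{lem:dsic}]
Fix a bidder $i$ and the types $t_{-i}$ of the others. For each market $\nu$
choose a key $w_\nu$, as a function of $t_{-i}$ alone, as follows. If at most
$G$ other bidders have home $\nu$, the letters of $w_\nu$ include the heads of
all their home keys. Otherwise $w_\nu$ is arbitrary.

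\emph{The matchings.} Let $t_i=(\nu,\sigma)$ have its home in level $k\ge2$. For
each market $\mu$ of level $k-1$, the \emph{$\mu$-imitator} of $t_i$ is the type
$(\mu,\sigma')$ with
\[
\sigma'_\nu=w_\nu-\sigma_\nu,\qquad
\sigma'_{\nu'}=\sigma_{\nu'}\quad(\nu'\ne\nu).
\]
For fixed $\mu$ and $\nu$, this is a perfect matching between the types with
home $\mu$ and the types with home $\nu$.

\emph{Feasibility.} All types have the same probability $f$. Send flow
$fQ_{k-1}/(\Delta_{k-1}\Delta_k)$ to each type of level $k\ge2$ from each of its
$\Delta_{k-1}$ imitators. A type of level $k$ receives $fQ_{k-1}/\Delta_k$ in
total; this also holds for $k=1$, as $Q_0=0$. If $k<L$, it imitates one type in
each of the $\Delta_{k+1}$ markets of the next level, so it sends
$fQ_k/\Delta_k$. If $k=L$ it sends nothing. Hence~\eqref{eq:div} holds, with
equality for $k<L$ and with a slack that does not depend on $t_{-i}$ for $k=L$.

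\emph{Virtual valuations.} In level $1$ we have
$\varphi_i(t,S)=v_i(S)\le1/Q_1$. In level $k\ge2$, taking the average over the
imitators $s$ of $t_i$,
\begin{equation}\label{eq:virtual}
\varphi_i(t,\cdot)=\frac{Q_k}{\Delta_k}\,v_i^{t_i}
-\frac{Q_{k-1}}{\Delta_k}\operatorname*{avg}_s v_i^s
=\frac1{\Delta_k}\operatorname*{avg}_s\big(g_{\LL(t_i)}-g_{\LL(s)}\big).
\end{equation}
We identify the blocks in $\LL(t_i)\setminus\LL(s)$. In markets before $\nu$,
type $t_i$ likes nothing. In markets after $\nu$, the two types like the same
blocks. In market $\nu$, type $t_i$ likes $B(\nu,d,a)$ when $d_a=\sigma_\nu$,
and for such a block $d_a+\sigma'_\nu=w_\nu$. So the difference consists of the
blocks $B(\nu,d,a)$ such that
\begin{equation}\label{eq:lonely}
d_a=\sigma_\nu,\quad\text{and no $d_b$ with $b\ne a$ has its head among the
letters of $w_\nu$.}
\end{equation}
Given an allocation, call bidder $i$ \emph{exceptional} if her level is at least
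$2$ and her bundle captures a block satisfying~\eqref{eq:lonely}.
By~\eqref{eq:virtual} and Lemma~\ref{lem:shapes}, a bidder of level $k\ge2$ has
virtual value at most $\gamma/\Delta_k$ if she is exceptional, and at most $0$
otherwise.

\emph{The objective.} Fix a profile and an allocation, and consider the
exceptional bidders with home $\nu$. By Lemma~\ref{lem:blocks}, their blocks
have a common lock $d$ and distinct slots. So there are at most $G$ of them.
Suppose that $N_\nu\le G$ and that there are two, $i$ and $i'$. The slot of $i'$
holds her home key, whose head is a letter of the key $w_\nu$ chosen for $i$.
This contradicts~\eqref{eq:lonely} for $i$. Thus there is at most one when
$N_\nu\le G$, and~\eqref{eq:supply} holds with
\[
y(t)=\frac1{Q_1}\sum_{\nu\le Q_1}N_\nu
+\sum_{k=2}^L\frac{\gamma}{\Delta_k}
\sum_{\nu=Q_{k-1}+1}^{Q_k}\big(1+G\cdot\one[N_\nu>G]\big).
\]
By~\eqref{eq:crowd}, $\E\,y(t)\le\lambda+3\gamma L$. Lemma~\ref{lem:weak}
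completes the proof.
\end{proof}

\subsection{Choice of the Parameters}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For the first two shapes take $\eta=1/\ln n$ and, by Bertrand's postulate, a
prime $G\in[\ln^3n,2\ln^3n]$. Then $L\le1+\ln^2n$, $\lambda\ge\frac13\ln^3n$ and
$\ln Q\ge\ln n-3\ln\ln n$. Lemmas~\ref{lem:bic} and~\ref{lem:dsic} give
\[
\frac{\bic}{\dsic}\ge\Big(1-O\big(\tfrac1{\ln n}\big)\Big)\gamma\ln Q
\ge\gamma\ln n-O(\log\log n).
\]
For the matroid shape take $\eta=\frac12$ and a prime
$G\in[\sqrt{\ln n},2\sqrt{\ln n}]$. Since $\gamma\lambda\ge\frac16$, we get
$\bic=\Omega(\log n)$. On the other hand,
$\dsic\le\frac G2+\frac{3(1+2\ln n)}{2G}=O(\sqrt{\log n})$. In all cases the
number of items is $2QG^{3G^2+1}=\exp(\log^{O(1)}n)$.
\end{proof}

\section{Proof of Tightness}\label{sec:tight}

\subsection{Interim Menus}

From now on fix an arbitrary instance and an optimal BIC auction. Averaging over
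the other bidders gives each type $t_i$ an \emph{option} $o_i(t_i)$, which
consists of a lottery over bundles and a price $p_i(t_i)$. Bidder $i$'s
\emph{menu} consists of these options and the null option, which gives nothing
at price $0$. We write $p(o)$ for the price of an option $o$.

All prices are nonnegative. Indeed, if the lowest one were $-c<0$, every type
would have interim utility at least $c$, and we could raise all of this bidder's
payments by $c$.

Each type prefers her own option $o_i=o_i(t_i)$ to every option $o$ in her menu.
For $\alpha\in(0,1)$ we can write this as
\begin{equation}\label{eq:discount}
(1-\alpha)\big(p(o)-p(o_i)\big)\ge
\big[v_i(o)-\alpha p(o)\big]-\big[v_i(o_i)-\alpha p(o_i)\big].
\end{equation}
This is the familiar observation that a proportional discount moves a buyer
towards more expensive options~\cite{BBHM,DW,RW}.

Let $Y_i$ be a bundle drawn from $o_i(t_i)$, with the pairs $(t_i,Y_i)$
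independent across bidders. Each pair is distributed like the type and the
bundle of bidder $i$ in the BIC auction. Hence
\begin{equation}\label{eq:exante}
\sum_i\Pr[j\in Y_i]\le1\qquad\text{for every item }j.
\end{equation}
The bundles $Y_i$ may overlap. For a set $I$ of bidders define
\[
\loss_I(t)=\E\Big[\sum_{i\in I}v_i(Y_i)
-\max_{\substack{S_i\subseteq Y_i\\ \text{disjoint}}}\sum_{i\in I}v_i(S_i)
\Bigm| t\Big]\ge0.
\]

\begin{lemma}[Transfer]\label{lem:transfer}
For every $I$ and $\alpha\in(0,1)$ there is a DSIC auction whose revenue at each
profile $t$ is nonnegative and at least
\[
\alpha\Big(\sum_{i\in I}p_i(t_i)-\frac{\loss_I(t)}{1-\alpha}\Big).
\]
\end{lemma}

\begin{proof}
Run VCG with fees on the bidders of $I$, with the following range. An outcome
names an option $o'_i$ from each menu and has fees $\alpha p(o'_i)$. It may use
any lottery over allocations in which the bundle of each bidder $i$ can be
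coupled to be a subset of a draw from $o'_i$. This range is a finite union of
polytopes, and the null options give it the closure property.

Let $(o_i^*)$ be the options selected at $t$. By monotonicity, the objective
attained is at most $\sum_i[v_i(o_i^*)-\alpha p(o_i^*)]$. Another outcome in the
range names the options $o_i=o_i(t_i)$, draws the bundles $Y_i$, and resolves
their overlaps optimally. Comparing the two,
\[
\sum_{i\in I}\big[v_i(o_i^*)-\alpha p(o_i^*)\big]\ge
\sum_{i\in I}\big[v_i(o_i)-\alpha p(o_i)\big]-\loss_I(t).
\]
Summing~\eqref{eq:discount} over $I$ now gives
$(1-\alpha)\sum_i(p(o_i^*)-p(o_i))\ge-\loss_I(t)$. The auction collects at least
$\alpha\sum_ip(o_i^*)$.
\end{proof}

For subadditive bidders the overlaps cost at most half of the value. The next
lemma is a Bayesian form of Feige's rounding bound~\cite{Fei}.
Appendix~\ref{app:half} proves it by the argument of Feldman, Fu, Gravin and
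Lucier~\cite{FFGL}.

\begin{lemma}\label{lem:half}
Let $(v_i,Y_i)$ be independent, finitely supported pairs, where the $v_i$ are
subadditive valuations and the $Y_i$ satisfy~\eqref{eq:exante}. Then
\[
\E\max_{\substack{S_i\subseteq Y_i\\ \text{disjoint}}}\sum_iv_i(S_i)
\ge\frac12\sum_i\E\,v_i(Y_i).
\]
\end{lemma}

\subsection{Low and High Types}

Put $D=\dsic$, $K=2+\ln n$ and $H=KD$. A type is \emph{low} if $v_i(M)\le H$,
and \emph{high} otherwise. Let $\mathcal E$ be the event that all types are low,
and let $\rho=\Pr[\mathcal E]$. Posting the price $H$ for the grand bundle earns
at least $H(1-\rho)$. Also $1-\rho\ge\rho\sum_i\Pr[t_i\text{ high}]$, as one
sees from the disjoint events that $i$ is the only high bidder. Hence
\begin{equation}\label{eq:high}
\rho\ge1-\frac1K\ge\frac12,\qquad H\sum_i\Pr[t_i\text{ high}]\le2D.
\end{equation}
Define the revenue and the welfare that come from low types:
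\[
R_{\rm low}=\sum_i\E\big[p_i(t_i)\one[t_i\text{ low}]\big],\qquad
V_{\rm low}=\sum_i\E\big[v_i(Y_i)\one[t_i\text{ low}]\big].
\]

\begin{lemma}\label{lem:high}
$\bic\le R_{\rm low}+8D$.
\end{lemma}

\begin{proof}
Visit the bidders in order, and offer each option $o$ of the bidder's menu at
price $H+p(o)/2$. She buys a best option if it gives her positive utility, and
the auction stops after the first sale. This is DSIC. Low types never buy, so
each bidder is reached with probability at least $\frac12$.

Let $a_i(t_i)$ be what bidder $i$ pays if she is reached, so that
$\sum_i\E\,a_i\le2D$. If she buys $o$, then~\eqref{eq:discount} gives
$p(o)\ge p_i(t_i)$, and so $p_i(t_i)\le2a_i(t_i)$. If she does not buy, then
$p_i(t_i)/2\le v_i(o_i)-p_i(t_i)/2\le H$. High types therefore contribute at
most $2\sum_i\E\,a_i+2H\sum_i\Pr[t_i\text{ high}]\le8D$ to $\bic$.
\end{proof}

The next lemma uses a known device: a uniform fee turns a logarithmic fraction
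of the welfare into revenue~\cite{LS,MiV}.

\begin{lemma}\label{lem:welfare}
$V_{\rm low}\le\frac{K}{K-1}\big(1+\ln(nK)\big)D=(\ln n+\ln\ln n+O(1))\,D$.
\end{lemma}

\begin{proof}
Run VCG over all allocations, with fee $c$ for every nonempty bundle. Let
$W(t,c)$ be its objective value and $N(t,c)$ the number of bidders it serves.
Then $\E\,N(t,c)\le\min\{n,D/c\}$. The function $W(t,\cdot)$ is continuous and
piecewise linear, with slope $-N(t,c)$ almost everywhere. On $\mathcal E$ we
have $W(t,H)=0$. Therefore
\[
\E\big[W(t,0)\one_{\mathcal E}\big]\le\int_0^H\min\{n,D/c\}\,dc
=\big(1+\ln(nK)\big)D.
\]
Now take a random profile and replace each high type by an independent draw
conditioned on being low. The new profile has the law of $t$ given $\mathcal E$.
Its optimal welfare is at least the welfare that the BIC auction gave to the low
bidders of the original profile. Thus
$V_{\rm low}\le\E[W(t,0)\mid\mathcal E]$, and~\eqref{eq:high} finishes the
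proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemma~\ref{lem:high} it suffices to bound $R_{\rm low}$. Individual
rationality gives $R_{\rm low}\le V_{\rm low}$, so Lemma~\ref{lem:welfare}
proves the first part.

For the other two parts, put each bidder in $I$ independently with probability
$\delta$. Let $\loss'_I$ be defined like $\loss_I$, but with the valuations of
high types replaced by zero. It is nonnegative, and it equals $\loss_I$ on
$\mathcal E$. Counting the revenue in Lemma~\ref{lem:transfer} only on
$\mathcal E$, we obtain
\begin{equation}\label{eq:master}
D\ge\alpha\Big(\delta\rho R_{\rm low}-\frac{\E\,\loss'_I}{1-\alpha}\Big).
\end{equation}

For subadditive bidders take $\delta=1$ and $\alpha=K^{-1/2}$.
Lemma~\ref{lem:half} gives $\E\,\loss'_I\le V_{\rm low}/2$, so
\[
R_{\rm low}\le\frac1\rho\Big(\sqrt K\,D+\frac{V_{\rm low}}{2(1-\alpha)}\Big)
\le\Big(\tfrac12\ln n+O(\sqrt{\log n})\Big)D.
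\]

For XOS bidders, give each $i\in I$ the items of $Y_i$ that no other bidder of
$I$ has drawn. Given $(t_i,Y_i)$ and $i\in I$, she loses each item with
probability at most $\delta$, by~\eqref{eq:exante}. Some additive valuation lies
below $v_i$ and agrees with it on $Y_i$, so her expected loss is at most
$\delta v_i(Y_i)$. Hence $\E\,\loss'_I\le\delta^2V_{\rm low}$. With
$\alpha=\frac12$ and $\delta=K^{-1/2}$, inequality~\eqref{eq:master} gives
\[
R_{\rm low}\le\frac2\rho\Big(\frac D\delta+\delta V_{\rm low}\Big)
\le(4+o(1))\sqrt{\ln n}\;D.\qedhere
\]
\end{proof}

\section{Settings with a Constant Ratio}\label{sec:constant}

We keep the menus and the bundles $Y_i$ of the previous section, and write
$V_{ij}=v_i(\{j\})$.

\subsection{Additive Bidders}

\begin{proof}[Proof of Theorem~\ref{thm:simple}, additive case]
Let $R_j=\max_{c\ge0}c\Pr[\max_kV_{kj}\ge c]$. Posting a price for each item
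shows that $\sum_jR_j\le\dsic$. Resolve overlaps by giving each item to a bidder
who values it most among those who drew it. Bidder $i$ loses $j\in Y_i$ only if
$\max_{k\ne i}V_{kj}\ge V_{ij}$. Given $(t_i,Y_i)$, her expected loss on $j$ is
therefore at most $R_j$. By~\eqref{eq:exante},
$\E\,\loss_{[n]}\le\sum_jR_j\le\dsic$. Lemma~\ref{lem:transfer} with
$\alpha=\frac12$ now gives $\dsic\ge\frac12\bic-\dsic$.
\end{proof}

\subsection{Unit-Demand Bidders}

Here we offer only options that can be delivered in full, after a common
scaling. A type whose option is missing will switch to another one, and we must
prevent this from overloading the items. We do so with prices from a matching
program, as in the welfare reductions of~\cite{BH,HKM}.

\begin{lemma}\label{lem:matching}
For every $A\subseteq T_i$, the options $o_i(s)$ with $s\in A$ can be priced and
offered together with the null option, with suitable random tie-breaking, so
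that $o_i(s)$ is bought with probability at most $f_i(s)$ and the revenue is at
least $\frac14\sum_{s\in A}f_i(s)p_i(s)$.
\end{lemma}

\begin{proof}
We drop the index $i$. Let $w(t,s)=v^t(o(s))-p(s)/2$ for $t\in T$ and $s\in A$.
Maximize $\sum w(t,s)x(t,s)$ over $x\ge0$, subject to $\sum_sx(t,s)\le f(t)$ and
$\sum_tx(t,s)\le f(s)$. Let $u(t),c(s)\ge0$ be optimal dual variables, so that
$u(t)+c(s)\ge w(t,s)$. Price $o(s)$ at $p(s)/2+c(s)$. Give type $t$ the option
$o(s)$ with probability $x(t,s)/f(t)$, and the null option otherwise. By
complementary slackness she always receives a best option, of utility $u(t)$.

Let $P=\sum x(t,s)p(s)$, so that the revenue is at least $P/2$. An option with
$c(s)>0$ is bought with probability exactly $f(s)$. Hence
$\sum_{s\in A:\,c(s)>0}f(s)p(s)\le P$. If $t\in A$ and $c(t)=0$, every option
$o$ that type $t$ receives satisfies $v^t(o)-p(o)/2\ge u(t)\ge w(t,t)$.
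By~\eqref{eq:discount}, $p(o)\ge p(t)$. Hence
$\sum_{t\in A:\,c(t)=0}f(t)p(t)\le P$ as well. Adding the two bounds proves the
lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}, unit-demand case]
In each option $o_i(s)$, replace every nonempty bundle by the favorite item of
type $s$ in it. This keeps the value for $s$ and raises it for no other type, so
\eqref{eq:discount} and~\eqref{eq:exante} still hold. The option is now a vector
of probabilities $y_{ij}(s)$, with $\sum_jy_{ij}(s)\le1$ and
$\sum_i\E\,y_{ij}\le1$.

For each item $j$ and integer $\ell\ge0$ we keep a \emph{pool} $(j,\ell)$. An
option \emph{uses} this pool if $2^{-\ell-1}<y_{ij}(s)\le2^{-\ell}$, and buying
it then adds $y_{ij}(s)$ to the pool's load. Let $q_{j\ell}$ be the expected
load if every type buys her own option, so that $\sum_\ell q_{j\ell}\le1$. The
pool is \emph{open} while its load is at most $2q_{j\ell}+(\ell+2)2^{-\ell}$.

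Visit the bidders in order. Apply Lemma~\ref{lem:matching} to each, with $A$ the
set of types whose options use only open pools. The final load of item $j$ is at
most
\[
\sum_{\ell\ge0}\big(2q_{j\ell}+(\ell+3)2^{-\ell}\big)\le10.
\]
Divide all purchased vectors and all payments by $10$. The resulting matrix has
row and column sums at most $1$, so it is the matrix of marginals of a random
matching. Each bidder gets a best option from a menu that she cannot influence,
so the auction is DSIC.

It remains to show that pools are rarely closed. Let $X$ be the load of
$(j,\ell)$ when some bidder arrives. Whatever the history, each earlier bidder
adds at most $2^{-\ell}$ to $X$, and in expectation she adds at most her share
of $q_{j\ell}$. Since $2^a\le1+a$ on $[0,1]$, successive conditioning gives
\[
\E\,2^{2^\ell X}\le\exp(2^\ell q_{j\ell})\le2^{2\cdot2^\ell q_{j\ell}}.
\]
By Markov's inequality the pool is closed with probability at most
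$2^{-\ell-2}$. This is less than $y_{ij}(s)/2$ for any option that uses it. A
union bound over $j$ shows that each option is offered with probability at least
$\frac12$. The revenue is thus at least
$\frac1{10}\cdot\frac14\cdot\frac12\,\bic$.
\end{proof}

\subsection{Subadditive Bidders with Independent Items}

Let $D^*$ be the supremum of the revenues of the auctions in
Theorem~\ref{thm:indep}. We begin with a core--tail decomposition in the manner
of~\cite{LY,RW,CZ}. The new step is Lemma~\ref{lem:core}, which extracts the
core by VCG with fees.

Consider the program that maximizes $\sum_{i,j}\E[V_{ij}x_{ij}(t_{ij})]$ over
functions $x_{ij}$ with values in $[0,1]$, subject to the matrix
$q_{ij}=\E\,x_{ij}$ having row and column sums at most $\frac14$. Take an
optimal solution, with optimal multipliers $\tau_i\ge0$ for the rows and
$\beta_j\ge0$ for the columns. \emph{Mark} the pair $(i,j)$ with probability
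$x_{ij}(t_{ij})$, using independent coins. By complementary slackness, marked
pairs have $V_{ij}\ge\tau_i+\beta_j$ and unmarked pairs have
$V_{ij}\le\tau_i+\beta_j$. Let $J_i$ be the set of items marked for bidder $i$,
and define
\[
\hat v_i(S)=v_i(S\setminus J_i),\qquad
R_{ij}=\max_{c\ge\tau_i+\beta_j}c\Pr[j\in J_i,\ V_{ij}\ge c].
\]
Let $\val$ be the maximum of $\sum_i\E\,\hat v_i(Y^*_i)$ over random bundles
$Y^*_i$ that depend on bidder $i$'s type and marks and satisfy~\eqref{eq:exante}.

\begin{lemma}\label{lem:tail}
We have $\sum_i\tau_i+\sum_j\beta_j\le8D^*$ and $\bic\le5D^*+2\val$.
\end{lemma}

\begin{proof}
Offer item $j$ to bidder $i$ at a price that attains $R_{ij}$. Call $(i,j)$
\emph{active} if it is marked and $V_{ij}$ is at least this price. Visit the
bidders in order and give each a best available active item, if there is one.
Every item that gives positive utility is active, so the coins only break ties.
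An active pair results in a sale if no other pair in its row or column is
marked, and this has conditional probability at least $\frac12$. Fixing the best
outcome of the coins, we get $\sum_{i,j}R_{ij}\le2D^*$. Complementary slackness
now gives the first claim:
\[
\frac14\Big(\sum_i\tau_i+\sum_j\beta_j\Big)
=\sum_{i,j}q_{ij}(\tau_i+\beta_j)\le\sum_{i,j}R_{ij}\le2D^*.
\]

For the second claim fix $i$. Let $U_j=V_{ij}\one[j\in J_i]$, so that
$c\Pr[U_j\ge c]\le R_{ij}$ for all $c>0$. Let $o^j$ be the option that a buyer
with valuation $w_j(S)=U_j\one[j\in S]$ chooses from $i$'s menu at half prices,
with ties broken by a fixed rule. This is a single-item mechanism. A posted
price is optimal among those~\cite{Mye}, so $\E\,p(o^j)\le2R_{ij}$.

Let $j^*$ maximize $U_j$. By monotonicity and subadditivity,
\[
w_{j^*}\le v_i\le w_{j^*}+\hat v_i+\sum_{l\ne j^*}U_l .
\]
Apply~\eqref{eq:discount} with $\alpha=\frac12$ and $o=o^{j^*}$. Since $o^{j^*}$
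is optimal for $w_{j^*}$, its right-hand side is at least
$w_{j^*}(o_i)-v_i(o_i)$. As all prices are nonnegative,
\[
p_i(t_i)\le\sum_jp(o^j)+2\hat v_i(o_i)+2\sum_{l\ne j^*}U_l.
\]
Given $U_l=c>0$, the event $l\ne j^*$ has probability at most
$\sum_{j\ne l}\Pr[U_j\ge c]\le\sum_jR_{ij}/c$. Also
$\sum_l\Pr[U_l>0]\le\frac14$. So the last sum has expectation at most
$\frac14\sum_jR_{ij}$. Summing over $i$ gives
$\bic\le\frac52\sum_{i,j}R_{ij}+2\val$.
\end{proof}

Call bidder $i$ \emph{quiet} if $J_i=\emptyset$, and put $Z=\bigcup_iJ_i$. Let
$W^\circ$ be the optimal welfare of the quiet bidders on the items outside $Z$.

\begin{lemma}\label{lem:quiet}
$\E\,W^\circ\ge\frac3{16}\val$.
\end{lemma}

\begin{proof}
On a separate probability space, draw types, marks and optimal bundles $Y_i^*$,
independently across bidders. Resample every marked coordinate from its law
conditioned on being unmarked, and let $\tilde v_i$ be the resulting valuation.
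It has the law of $v_i$ given that $i$ is quiet. It also dominates the
$\hat v_i$ of that space, because the unmarked coordinates are unchanged. Hence
$\sum_i\E\,\tilde v_i(Y_i^*)\ge\val$.

In the original space, condition on $J_1,\dots,J_n$. The quiet bidders then have
independent valuations distributed as $\tilde v_i$. Lemma~\ref{lem:half}, applied
with $Z$ fixed, gives
\[
\E[W^\circ\mid J_1,\dots,J_n]\ge
\frac12\sum_{i\text{ quiet}}\E\,\tilde v_i(Y_i^*\setminus Z).
\]
Bidder $i$ is quiet with probability at least $\frac34$. Given this, the items
lie in $Z$ independently, each with probability at most $\frac14$. So
$Y_i^*\setminus Z$ can be coupled to contain a uniformly random subset of
$Y_i^*$. Such a subset has the same law as its complement in $Y_i^*$, so by
subadditivity it keeps at least half of the value in expectation. The three
factors multiply to $\frac3{16}$.
\end{proof}

\begin{lemma}\label{lem:core}
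$\val\le2394\,D^*$.
\end{lemma}

\begin{proof}
By linear programming duality there are item prices $\pi_j\ge0$ with
\[
\val=\pi(M)+\sum_i\E\max_S\big(\hat v_i(S)-\pi(S)\big),
\]
where $\pi(S)=\sum_{j\in S}\pi_j$. Put $\pi'=\pi+\beta$ and
\[
h_i(X)=\max_{S\subseteq X}\big(\hat v_i(S)-\pi'(S)\big),\qquad
s_i=2\,\E\,h_i(M)+\tau_i .
\]
By Lemma~\ref{lem:tail}, the number $C=\pi'(M)+\sum_is_i$ is at most
$2\val+8D^*$.

We first bound the tail of $h_i(M)$ by the stopping argument of
Hoffmann-J{\o}rgensen~\cite{HJ}. The function $h_i$ is monotone and subadditive,
it is at most $\tau_i$ on single items, and $h_i(X)$ depends only on the
coordinates and marks in $X$. Reveal the items one by one, and stop when $h_i$
of the revealed set exceeds $2\,\E\,h_i(M)$. This happens with probability at
most $\frac12$. At that moment $h_i$ of the revealed set is at most $s_i$, and
the remaining items are independent of what we have seen. So for every integer
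$k\ge1$,
\[
\Pr[h_i(M)>ks_i]\le\tfrac12\Pr[h_i(M)>(k-1)s_i]\le2^{-k}.
\]
It follows that $\E\,(h_i(M)-7s_i)^+\le s_i/64$.

Now run VCG over all allocations, with fee $\frac1{32}(s_i+\pi'(S))$ when bidder
$i$ receives $S\ne\emptyset$. Let $(S_i^*)$ be its allocation, and let $F$ be the
total of its fees, so that $\E\,F\le D^*$. For every bidder who is served,
$\hat v_i(S_i^*)\le h_i(M)+\pi'(S_i^*)$. Therefore
\begin{equation}\label{eq:above}
\E\sum_i\hat v_i(S_i^*)\le7\cdot32\,\E\,F+\sum_i\E\,(h_i(M)-7s_i)^+
\le224D^*+\frac C{64}.
\end{equation}

Compare $(S_i^*)$ with another allocation. Each bidder who is not quiet keeps
only $S_i^*\cap J_i$, and the quiet bidders share the items outside $Z$
optimally. Its fees are at most $C/32$, so optimality of $(S_i^*)$ gives
\[
\sum_iv_i(S_i^*)\ge\sum_iv_i(S_i^*\cap J_i)+W^\circ-\frac C{32}.
\]
By subadditivity, $\sum_i\hat v_i(S_i^*)\ge W^\circ-C/32$. Together
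with~\eqref{eq:above} and Lemma~\ref{lem:quiet}, this yields
\[
\frac3{16}\val\le224D^*+\frac3{64}\big(2\val+8D^*\big),
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
Lemmas~\ref{lem:tail} and~\ref{lem:core} give $\bic\le4793\,D^*$.
\end{proof}

\section{Conclusion}

Even with independent and identically distributed bidders, dominant strategies
can cost the seller almost all of her revenue. We determined the order of this
cost for the standard valuation classes, and its leading constant for general
and for subadditive valuations. The lower bounds show that the duality method
of~\cite{GK} remains effective with many bidders, in instances whose optimal
auction we do not know.

Several questions remain. We did not optimize the constants $4$, $80$ and
$4800$, and the exact ratio for additive bidders is open. So is the leading
constant in the XOS bound. Our lower bounds use quasi-polynomially many items,
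and it would be interesting to know the worst ratio as a function of $m$.
Finally, Theorem~\ref{thm:indep} relies on exact welfare maximization. It does
not decide whether posted prices with entry fees achieve a constant for
subadditive bidders.

\begin{thebibliography}{99}\small
\bibitem{BBHM} M.-F. Balcan, A. Blum, J. D. Hartline and Y. Mansour. Reducing
mechanism design to algorithm design via machine learning. \emph{JCSS}, 2008.
\bibitem{BaH} M.-F. Balcan and N. Harvey. Learning submodular functions.
\emph{STOC}, 2011.
\bibitem{BH} X. Bei and Z. Huang. Bayesian incentive compatibility via
fractional assignments. \emph{SODA}, 2011.
\bibitem{BKSYY} K. B\'erczi, T. Kir\'aly, T. Schwarcz, Y. Yamaguchi and
Y. Yokoi. Hypergraph characterization of split matroids. \emph{JCTA}, 2023.
\bibitem{BCKW} P. Briest, S. Chawla, R. Kleinberg and S. M. Weinberg. Pricing
randomized allocations. \emph{SODA}, 2010.
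\bibitem{CCW} Y. Cai, Z. Chen and J. Wu. Simultaneous auctions are approximately
revenue-optimal for subadditive bidders. \emph{FOCS}, 2023.
\bibitem{CDW} Y. Cai, N. R. Devanur and S. M. Weinberg. A duality based unified
approach to Bayesian mechanism design. \emph{STOC}, 2016.
\bibitem{CZ} Y. Cai and M. Zhao. Simple mechanisms for subadditive buyers via
duality. \emph{STOC}, 2017.
\bibitem{CCDHKR} S. Chawla, D. Christou, T. Dang, Z. Huang, G. Kehne and
R. Rezvan. A multi-dimensional online contention resolution scheme for revenue
maximization. \emph{SODA}, 2025.
\bibitem{CMS} S. Chawla, D. Malec and B. Sivan. The power of randomness in
Bayesian optimal mechanism design. \emph{Games and Economic Behavior}, 2015.
\bibitem{DW} C. Daskalakis and S. M. Weinberg. Symmetries and optimal
multi-dimensional mechanism design. \emph{EC}, 2012.
\bibitem{DKL} P. D\"utting, T. Kesselheim and B. Lucier. An $O(\log\log m)$
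prophet inequality for subadditive combinatorial auctions. \emph{FOCS}, 2020.
\bibitem{Fei} U. Feige. On maximizing welfare when utility functions are
subadditive. \emph{SIAM J. Comput.}, 2009.
\bibitem{FFGL} M. Feldman, H. Fu, N. Gravin and B. Lucier. Simultaneous auctions
are (almost) efficient. \emph{STOC}, 2013.
\bibitem{GGKMS} A. Gershkov, J. K. Goeree, A. Kushnir, B. Moldovanu and X. Shi.
On the equivalence of Bayesian and dominant strategy implementation.
\emph{Econometrica}, 2013.
\bibitem{GH} Y. Giannakopoulos and J. Hahn. On the power of determinism in
multi-item auctions. arXiv:2609.35711, 2026.
\bibitem{GK} Y. Giannakopoulos and E. Koutsoupias. Duality and optimality of
auctions for uniform distributions. \emph{EC}, 2014. arXiv:1404.2329.
\bibitem{HN} S. Hart and N. Nisan. Selling multiple correlated goods: Revenue
maximization and menu-size complexity. \emph{J. Economic Theory}, 2019.
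\bibitem{HKM} J. D. Hartline, R. Kleinberg and A. Malekian. Bayesian incentive
compatibility via matchings. \emph{SODA}, 2011.
\bibitem{HJ} J. Hoffmann-J{\o}rgensen. Sums of independent Banach space valued
random variables. \emph{Studia Mathematica}, 1974.
\bibitem{Hua} Y. Huang. A Bulow--Klemperer theorem for bundling and improved
approximation bounds for simple auctions. arXiv:2610.24973, 2026.
\bibitem{JPW} Y. Jiang, D. C. Parkes and T. Wang. Duality for optimal
multi-item, multi-bidder auction design: Revenue certificates through deep
learning. arXiv:2606.10112, 2026.
\bibitem{LLN} B. Lehmann, D. Lehmann and N. Nisan. Combinatorial auctions with
decreasing marginal utilities. \emph{Games and Economic Behavior}, 2006.
\bibitem{LY} X. Li and A. C.-C. Yao. On revenue maximization for selling
multiple independently distributed items. \emph{PNAS}, 2013.
\bibitem{LS} A. Likhodedov and T. Sandholm. Approximating revenue-maximizing
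combinatorial auctions. \emph{AAAI}, 2005.
\bibitem{MV} A. M. Manelli and D. R. Vincent. Bayesian and dominant-strategy
implementation in the independent private-values model. \emph{Econometrica},
2010.
\bibitem{MiV} S. Micali and P. Valiant. Resilient mechanisms for truly
combinatorial auctions. MIT CSAIL technical report, 2008.
\bibitem{Mye} R. B. Myerson. Optimal auction design. \emph{Mathematics of
Operations Research}, 1981.
\bibitem{Nis} N. Nisan. The communication complexity of approximate set packing
and covering. \emph{ICALP}, 2002.
\bibitem{OM} G. Okada and S. Mikami. Revenue-optimal auctions for two additive
bidders with two uniformly valued items. arXiv:2611.38727, 2026.
\bibitem{PL} R. Paes Leme. Gross substitutability: An algorithmic survey.
\emph{Games and Economic Behavior}, 2017.
\bibitem{RW} A. Rubinstein and S. M. Weinberg. Simple mechanisms for a
subadditive buyer and applications to revenue monotonicity. \emph{ACM TEAC},
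2018.
\bibitem{TW} P. Tang and Z. Wang. Optimal auctions for negatively correlated
items. \emph{EC}, 2016.
\bibitem{Yao15} A. C.-C. Yao. An $n$-to-$1$ bidder reduction for multi-item
auctions and its applications. \emph{SODA}, 2015.
\bibitem{Yao17} A. C.-C. Yao. Dominant-strategy versus Bayesian multi-item
auctions: Maximum revenue determination and comparison. \emph{EC}, 2017.
\end{thebibliography}

\appendix

\section{The Matroid Shape}\label{app:matroid}

We show that $\kappa=r\,g_\LL$ is a matroid rank function. Matroids of this kind
appear in~\cite{BaH,BKSYY}. Since $\gamma r$ is an integer, $\kappa$ is
integer-valued. It is monotone and satisfies $0\le\kappa(S)\le|S|$. It remains
to prove submodularity.

Write $\kappa(S)=\min_A\big(c(A)+|S\setminus A|\big)$. Here $A$ ranges over
$\emptyset$, the blocks outside $\LL$, and $M$, and $c(A)$ equals $0$,
$(1-\gamma)r$ and $r$ respectively. Let $A$ and $A'$ attain the minimum for
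bundles $X$ and $X'$. Counting item by item,
\[
|X\setminus A|+|X'\setminus A'|\ge
|(X\cup X')\setminus(A\cup A')|+|(X\cap X')\setminus(A\cap A')|.
\]
If $A$ and $A'$ are nested, this immediately gives
$\kappa(X)+\kappa(X')\ge\kappa(X\cup X')+\kappa(X\cap X')$. Otherwise they are
distinct blocks, and $|A\cap A'|\le r/G\le(1-2\gamma)r$. Then
\begin{align*}
\kappa(X\cup X')+\kappa(X\cap X')&\le r+|X\cap X'|\\
&\le r+(1-2\gamma)r+|X\setminus A|+|X'\setminus A'|
=\kappa(X)+\kappa(X').
\end{align*}

\section{Proof of Lemma~\ref{lem:half}}\label{app:half}

Fix $\varepsilon>0$ and a multiple $\bar b$ of $\varepsilon$ that exceeds every
possible value $v_i(M)$. Consider the following finite Bayesian game. Bidder $i$
learns $(v_i,Y_i)$ and bids a multiple of $\varepsilon$ in $[0,\bar b]$ on each
item. Each item goes to a highest bidder, with ties broken by index, and she
pays her bid. Her value for winning $S$ is $v_i(S\cap Y_i)$.

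Fix a mixed Bayes--Nash equilibrium. A bid of $\bar b$ that wins with positive
probability is strictly worse than bidding $0$ on that item. If anyone bid
$\bar b$, some such bid would win. So $\bar b$ is almost surely not used.

Let $\pi_j$ be the expected winning bid on item $j$. Fix $i$ and $(v_i,Y_i)$,
and let $b$ be the vector of the highest bids of the others. It is independent
of $(v_i,Y_i)$. Bidder $i$ could draw an independent copy $b'$ of $b$, bid
$b'_j+\varepsilon$ on each $j\in Y_i$, and bid $0$ elsewhere. She would win at
least $\{j\in Y_i:b'_j\ge b_j\}$. This set has the same law as
$\{j\in Y_i:b_j\ge b'_j\}$, and the two sets cover $Y_i$. By subadditivity, her
equilibrium utility is therefore at least
\[
\frac12v_i(Y_i)-\sum_{j\in Y_i}(\pi_j+\varepsilon).
\]
Take expectations, sum over $i$, and use~\eqref{eq:exante}. Adding the expected
revenue $\sum_j\pi_j$ shows that the expected equilibrium welfare is at least
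$\frac12\sum_i\E\,v_i(Y_i)-m\varepsilon$. This welfare is attained by disjoint
subsets of the bundles $Y_i$. Letting $\varepsilon\to0$ completes the proof.
\qed

\end{document}
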